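\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,hyperref,times}

\title{The second-order term for optimal spherical codes on $S^2$, $S^8$ and $S^{24}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\av}{av}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\begin{abstract}
As the minimal angle $\theta$ tends to zero, the density of an optimal spherical code on $S^n$ tends to the sphere packing density of $\R^n$. We show that for $n=2,8,24$ it falls short of this limit by $\theta^{2/3}$, up to a power of $\log(1/\theta)$. In particular, the best minimal distance of $N$ points on $S^2$ is $(8\pi/(\sqrt3N))^{1/2}-N^{-5/6+o(1)}$, so the exponent in van der Waerden's construction of 1952 is the true one. The proof combines linear programming bounds with a nearly sharp stability theorem for the hexagonal, $E_8$ and Leech packings.
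\end{abstract}

\maketitle

\section{Introduction}

Let $M_n(\theta)$ be the largest number of points on the unit sphere $S^n\subseteq\R^{n+1}$ with pairwise angular distances at least $\theta$. In the notation of \cite{BV}, this is the largest $N$ for which an $(n+1,N,\cos\theta)$ spherical code exists.

Exact results are scarce. Linear programming bounds settle the sharp codes \cite{Lev}. Bachoc and Vallentin \cite{BV} showed that semidefinite programming can settle further cases, and more were found in \cite{CLL,LLM}. On $S^2$, where the question is called the Tammes problem, some small cases have been solved geometrically \cite{Rob,MT}. In a fixed dimension $n\geq2$ all these results concern finitely many angles. Here we ask how good an optimal code is when $\theta$ is small.

To first order the answer is given by the densest sphere packing of $\R^n$. We consider the dimensions $n=2,8,24$. Let $\Lambda$ be the hexagonal lattice, the $E_8$ root lattice or the Leech lattice, scaled to covolume $1$. Its minimal distance $\lambda$ is $(4/3)^{1/4}$, $\sqrt2$ or $2$, and it gives a densest packing \cite{FT,Via,CKMRV}. Define the \emph{deficit} $\eps_n(\theta)$ by
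\begin{equation}
M_n(\theta)=\vol(S^n)\,(\lambda/\theta)^n\,\bigl(1-\eps_n(\theta)\bigr).
\end{equation}
It tends to zero with $\theta$. The problem is to find the rate, which measures the price of curvature.

On $S^2$, the bound of Fejes T\'oth \cite{FT43} from 1943 gives $\eps_2(\theta)\geq-O(\theta^2)$, and its refinement in \cite{Rob} has an error of the same order. In the other direction van der Waerden \cite{vdW}, improving on \cite{HW}, constructed codes with deficit $O(\theta^{2/3})$. To our knowledge this gap has not been narrowed since, and for $n=8,24$ no second-order term was known. Our main theorem closes the gap up to a logarithmic factor.

\begin{theorem}
\label{main}
Let $n\in\{2,8,24\}$. There is a constant $C$ such that for all sufficiently small $\theta$
\[
\frac{\theta^{2/3}}{(\log(1/\theta))^{C}}\;\leq\;\eps_n(\theta)\;\leq\;C\,\theta^{2/3}.
\]
\end{theorem}

The lower bound is the new part. Inverting the relation, an optimal code of $N$ points on $S^n$ has minimal angle
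\[
\lambda\,\bigl(\vol(S^n)/N\bigr)^{1/n}\bigl(1-N^{-2/(3n)+o(1)}\bigr).
\]
For the Tammes problem this is $(8\pi/(\sqrt3N))^{1/2}-N^{-5/6+o(1)}$. So the bound of Fejes T\'oth overestimates the size of a code by $N^{2/3+o(1)}$ points.

The main step is a statement about Euclidean space. A \emph{packing} is a set $X\subseteq\R^n$ with distances at least $\lambda$, and a \emph{crystal} is a congruent copy of $\Lambda$. We write $\av$ for an average and put $\delta_X(y)=\min\{1,\dist(y,X)\}$. Then
\begin{equation}
D_{x,r}(X,X')=\av_{B(x,r)}|\delta_X-\delta_{X'}|,\qquad
E_r(x)=\min_{Y\text{ crystal}}D_{x,r}(X,Y)
\end{equation}
measure how far $X$ is from $X'$, and from a single crystal, in the ball $B(x,r)$.

\begin{theorem}
\label{stability}
Let $n\in\{2,8,24\}$. There is a constant $C$ such that for every periodic packing with $1-\eps$ points per unit volume and every $r\geq C$, the average of $E_r$ over a period is at most $\eps\,r\,(\log r)^C$.
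\end{theorem}

Thus a nearly optimal packing is a polycrystal whose grains have size almost $1/\eps$. Apart from the logarithm this is best possible: fill a checkerboard of cubes of side $1/\eps$ with two differently oriented crystals. The closest earlier results are the stability estimates of B\"or\"oczky, Radchenko and Ramos \cite{BRR} in dimensions $8$ and $24$. What matters for us is that the bound is linear in $\eps$ and almost linear in $r$.

Several ideas are borrowed. The identification of the lattice from a tight linear programming bound follows Cohn and Elkies \cite{CE}. Passing from local to global order through a rigidity estimate is a theme of elasticity and crystallization; see \cite{FJM,Th,CCF,FKS}. The difficulty here is that dislocations may be present, so the displacement of a packing from a crystal is defined only modulo $\Lambda$. We handle this by a Korn inequality for torus-valued functions, whose proof uses the linearity test of Blum, Luby and Rubinfeld \cite{BLR} and the stability argument of Hyers \cite{Hy}.

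We expect that the logarithms can be removed from both theorems, but we cannot prove this. Our constants are not explicit, so the results do not decide any individual case.

Section~\ref{constructions} recalls the construction and collects properties of crystals. In Section~\ref{lp} we show that a dense packing is close to a crystal at bounded scales. Section~\ref{rigidity} carries this information to large scales. In Section~\ref{proofs} we compare it with the holonomy of the sphere and prove both theorems.

\section{Constructions and properties of crystals}
\label{constructions}

Throughout, $c$ and $C$ are positive constants which depend only on $\Lambda$ and may change from line to line. We write $a\asymp b$ for $ca\leq b\leq Ca$.

We rescale the sphere to radius $R=\lambda/\theta$ and call it $S$. A code is then a set $X\subseteq S$ with geodesic distances at least $\lambda$, and its deficit is $1-|X|/\vol(S)$. Let $\exp_z$ be the exponential map at $z\in S$ and $\log_z$ its local inverse. The following is van der Waerden's estimate; we include a proof for all three dimensions.

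\begin{proposition}
\label{construction}
For large $R$ there is a code in $S$ with deficit at most $CR^{-2/3}$.
\end{proposition}

\begin{proof}
Put $L=R^{2/3}$ and take the Voronoi cells of a maximal $L$-separated subset of $S$. Each cell has volume at least $cL^n$, diameter at most $2L$ and a bounded number of faces. So the points within $\lambda/2$ of its boundary make up a fraction at most $C/L$ of it.

On a cell with center $z$, the map $\exp_z$ does not increase volume and multiplies distances by at least $1-CL^2/R^2$. Apply it to a random translate of $(1+2CL^2/R^2)\Lambda$, and keep the points which lie in the cell at distance at least $\lambda/2$ from its boundary. Together these points form a code with expected deficit $O(L^2/R^2+1/L)$.
\end{proof}

Let $\T=\R^n/\Lambda$, and let $|\cdot|$ on $\T$ denote the distance to $0$. If $Y=a+Q\Lambda$ with $Q$ orthogonal, we call
\[
\Phi:\R^n\to\T,\qquad \Phi(y)=Q^{-1}(y-a),
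\]
a \emph{phase map} of $Y$ with \emph{frame} $Q$. The other phase maps of $Y$ are the maps $g\Phi$, with $g$ in the finite group $G$ of linear isometries of $\Lambda$. For crystals $Y,Y'$ let $\angle(Y,Y')$ be the minimum of $\|Q-Q'\|$ over their frames. This is a pseudometric.

\begin{lemma}
\label{two crystals}
There is an $r_0$ such that for all crystals $Y,Y'$, all $x$ and all $r\geq r_0$,
\[
D_{x,r}(Y,Y')\asymp\min\Bigl\{1,\;\min_{\Phi,\Phi'}\bigl(|\Phi(x)-\Phi'(x)|+r\|Q-Q'\|\bigr)\Bigr\}.
\]
\end{lemma}

\begin{proof}
The upper bound follows from $|\delta_Y-\delta_{Y'}|\leq|\Phi-\Phi'|$.

For the lower bound choose $r_*$ so large that every ball of radius $r_*-1$ contains an affine lattice basis of every crystal. Then $D_{y,r_*}(Y,Y')=0$ implies $Y=Y'$. By compactness, if $D_{y,r_*}$ is small, then each of the $n+1$ basis points $a\in Y$ is close to a point $a'\in Y'$. The integral of $|\delta_Y-\delta_{Y'}|$ near $a$ is at least $c|a-a'|$. This proves the lower bound for $r=r_*$.

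Now let $r\geq2r_*$ and suppose that $D_{x,r}$ is small. The average of $D_{y,r_*}$ over $y\in B(x,r/2)$ is at most $2^nD_{x,r}$. So there are phase maps for which $\|Q-Q'\|$ is small. For the other maps $g\Phi'$ the frames differ by at least $c$. Hence $D_{y,r_*}\geq c|\Phi(y)-\Phi'(y)|$ for every $y$.

Finally, an affine map $y\mapsto p+K(y-x)$ into $\T$ has average size at least $c\min\{1,|p|+r\|K\|\}$ on $B(x,r/2)$. This is seen by composing it with a basis of the characters of $\T$.
\end{proof}

In particular, for two crystals $D_{x,r}$ changes by a bounded factor if we move $x$ by $O(r)$ or multiply $r$ by a bounded factor.

\section{Linear programming bounds}
\label{lp}

We need a local form of the optimality of $\Lambda$ which keeps track of the slack. Fix a smooth radial function $\chi$ with $0\leq\chi\leq1$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Put $\chi_\ell(y)=\chi(y/\ell)$ and
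\[
\mathcal D_\ell(X)=\ell^{-n}\Bigl(\int\chi_\ell^2-\sum_{x\in X}\chi_\ell(x)^2\Bigr).
\]

\begin{theorem}
\label{local}
Let $n\in\{2,8,24\}$ and fix $r_1\geq1$. With constants that may depend on $r_1$, every packing $X$ satisfies
\[
c\av_{B(0,\ell/2)}E_{r_1}\leq\mathcal D_\ell(X)+C\ell^{-2}\qquad\text{for all }\ell\geq C.
\]
\end{theorem}

It is essential that the error is $\ell^{-2}$ and not $\ell^{-1}$. In the plane, Voronoi cells take the place of linear programming.

\begin{proof}[Proof for $n=2$]
Let $V_x$ be the part of the Voronoi cell of $x\in X$ within distance $10$ of $x$, and put $e(x)=\vol(V_x)-1$. Let $U$ be the set of points at distance more than $10$ from $X$. A Voronoi cell has area at least $1$, with equality only for the regular hexagon with inradius $\lambda/2$; see \cite{FT}. If the cell reaches distance $10$, then clearly $e(x)>1$. So $e\geq0$.

Suppose that $e(x)$ is small. By compactness, $V_x$ is cut out by six points of $X$, close to the vertices of a regular hexagon, at distances $d_1,\dots,d_6$ from $x$. The hexagon with parallel sides and inradius $\lambda/2$ lies in $V_x$ and has area at least $1$. Hence $\sum(d_i-\lambda)\leq Ce(x)$. The six angles at $x$ add up to $2\pi$, and by the packing condition each is at least $\pi/3-Ce(x)$. So the six points lie within $Ce(x)$ of the vertices of a regular hexagon of side $\lambda$ centered at $x$.

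This has two consequences, both trivial when the right-hand side is not small. First, $|\int_{V_x}(y-x)\,dy|\leq Ce(x)$. Second, for a suitable constant $T$,
\begin{equation}
\label{planar}
E_{r_1}(y)\leq C\Bigl(\sum_{x\in X\cap B(y,T)}e(x)+\vol(U\cap B(y,T))\Bigr).
\end{equation}
Indeed, if the right-hand side is small, there is a point of $X$ within distance $11$ of $y$. Starting there, the hexagons fit together along common triangles and leave no room for further points.

By Taylor expansion and the first consequence,
\[
\int_{V_x}\chi_\ell^2\geq(1+e(x))\chi_\ell(x)^2-\frac{Ce(x)\chi_\ell(x)}{\ell}-\frac C{\ell^2}
\geq\Bigl(1+\frac{e(x)}2\Bigr)\chi_\ell(x)^2-\frac{C}{\ell^2}.
\]
Summing over the $O(\ell^2)$ points near the support of $\chi_\ell$ gives
\[
\ell^2\mathcal D_\ell(X)+C\geq\frac12\sum_xe(x)\chi_\ell(x)^2+\int_U\chi_\ell^2 .
\]
Now integrate \eqref{planar} over $B(0,\ell/2)$.
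\end{proof}

For $n=8$ and $n=24$ we use the optimal auxiliary functions of Viazovska \cite{Via} and of Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV}. These are radial Schwartz functions $f$ with the following properties:
\begin{enumerate}
\item[(a)] $f(0)=\widehat f(0)=1$ and $\widehat f\geq0$;
\item[(b)] $f(\lambda)=0$, and for $r>\lambda$ one has $f(r)=-\sin^2(\pi r^2/2)J(r)$, where $J$ is continuous and positive.
\end{enumerate}
In both papers $J$ is given as a Laplace transform of a nonnegative function. We also have
\begin{enumerate}
\item[(c)] $f'(\lambda)<0$.
\end{enumerate}
To see this, consider the Poisson formula $\sum_{v\in\Lambda}f(tv)=t^{-n}\sum_{v\in\Lambda}\widehat f(v/t)$. At $t=1$ it shows that $\widehat f$ vanishes on $\Lambda\setminus\{0\}$, necessarily to second order. Differentiating at $t=1$ gives $\tau\lambda f'(\lambda)=-n$, where $\tau$ is the kissing number of $\Lambda$.

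So $f$ controls the contact distances linearly and the other distances only quadratically. The next lemma shows that the contact distances are enough. An \emph{infinitesimal motion} is a map $a\mapsto Ka+p$ with $K$ skew-symmetric.

\begin{lemma}
\label{infinitesimal}
Let $n\in\{8,24\}$. For every finite $F_1\subseteq\Lambda$ there are a finite $F_2$ with $F_1\subseteq F_2\subseteq\Lambda$ and a constant $C$ with the following property. Suppose that $w:F_2\to\R^n$ satisfies
\[
|\langle v,w(a+v)-w(a)\rangle|\leq\eta
\]
whenever $a,a+v\in F_2$ and $|v|=\lambda$. Then on $F_1$ the map $w$ is within $C\eta$ of an infinitesimal motion.
\end{lemma}

\begin{proof}
A finitely supported linear functional which vanishes on all solutions of a system of finitely supported linear equations is a finite linear combination of these equations. So it suffices to treat the case where $w$ is defined on all of $\Lambda$ and $\eta=0$.

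There are linearly independent minimal vectors $v_1,\dots,v_n$ whose differences are also minimal. In the standard coordinates \cite{CS}, take $e_1+e_j$ for $2\leq j\leq8$ and $(\frac12,\dots,\frac12)$ in $E_8$. In the Leech lattice take $(4e_j-4e_1)/\sqrt8$ for $2\leq j\leq24$ and $(-3,1,\dots,1)/\sqrt8$.

Put $w_i=\langle v_i,w\rangle$, and let $D_i$ be the difference operator with step $v_i$. The hypothesis gives $D_iw_i=0$ and $(D_i-D_j)(w_i-w_j)=0$, so $D_iw_j=-D_jw_i$. Thus $D_kD_iw_j$ is symmetric in $k,i$ and antisymmetric in $i,j$, which forces it to vanish. So $w$ is an infinitesimal motion on each coset of $\Lambda'=\sum\Z v_i$. The same holds for each $g\Lambda'$ with $g\in G$.

The lattice $\Lambda''=\bigcap_gg\Lambda'$ has finite index. Let $m_a$ be the infinitesimal motion which agrees with $w$ on $a+\Lambda''$. Then $m_a=m_{a+v}$ for all $v\in g\Lambda'$. The lattices $g\Lambda'$ generate $\Lambda$, because $G$ is transitive on the minimal vectors and these generate $\Lambda$. So $m_a$ does not depend on $a$.
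\end{proof}

\begin{proof}[Proof of Theorem~\ref{local} for $n=8,24$]
Choose a Schwartz function $\psi\geq0$ with $\int\psi=1$ such that $\widehat\psi$ is supported in a ball around $0$, of radius less than $1$, on which $\widehat f\geq1/2$. Write $\psi_X(y)=\sum_{x\in X}\psi(y-x)$ and define
\[
e_T(y)=\sum_{\substack{x,x'\in X\cap B(y,T)\\x\neq x'}}|f(x-x')|+\int_{B(y,T)}(\psi_X-1)^2 .
\]
We claim that for a suitable constant $T$,
\begin{equation}
\label{local claim}
E_{r_1}(y)\leq Ce_T(y).
\end{equation}

First consider a sequence of packings $X_j$ and radii $T_j\to\infty$ with $e_{T_j}(0)\to0$. A subsequence converges locally to a packing $X_\infty$ with $\psi_{X_\infty}\equiv1$, so $X_\infty$ has one point per unit volume. By (b), all its squared distances are even integers. After a translation it therefore generates an even integral lattice $\Lambda_\infty$ of full rank and covolume at most $1$. This lattice must be unimodular.

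Poisson summation gives $\psi_{\Lambda_\infty}\equiv1$, and $\psi\geq0$, so $X_\infty=\Lambda_\infty$. An even unimodular lattice of minimal distance at least $\lambda$ is congruent to $\Lambda$; see \cite{CS}. Consequently, if $T$ is large and $e=e_T(y)$ is small, then $X$ is as close as we like to a crystal on any prescribed ball around $y$.

Apply Lemma~\ref{infinitesimal} to $F_1=\Lambda\cap B(0,r_1+4)$. After a congruence taking $y$ to a point of $B(0,2)$, the points of $X$ near $F_2$ are $a+w(a)$ with $a\in F_2$ and $w$ small. By (b) and (c), all their distances differ from those in $F_2$ by $O(\sqrt e)$, and the contact distances differ by $O(e)$.

The first fact allows us to assume $|w|\leq C\sqrt e$ after another congruence. The second then gives the hypothesis of the lemma with $\eta=Ce$. So on $F_1$ the map $w$ is within $Ce$ of an infinitesimal motion of size $O(\sqrt e)$. Such a motion differs by $O(e)$ from the displacement of a congruence. This proves \eqref{local claim} for small $e$, and otherwise it is trivial.

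Now let $\mu$ be the measure with mass $\chi_\ell(x)$ at each $x\in X$, and let $\nu=\chi_\ell(y)\,dy$. Since $f$ is even and $\int f=1$, we have $f*\nu=\chi_\ell+O(\ell^{-2})$. Expanding $\int\widehat f\,|\widehat\mu-\widehat\nu|^2=\langle f*(\mu-\nu),\mu-\nu\rangle$ gives
\begin{equation}
\label{slack}
\sum_{x\neq x'}\chi_\ell(x)\chi_\ell(x')|f(x-x')|+\int\widehat f\,|\widehat\mu-\widehat\nu|^2
=\ell^n\bigl(\mathcal D_\ell(X)+O(\ell^{-2})\bigr).
\end{equation}
The integral is at least $\frac12\int|\psi*(\mu-\nu)|^2$. On $B(0,3\ell/4)$ we have $\psi*(\mu-\nu)=\psi_X-1+O(\ell^{-2})$. So $\int_{B(0,\ell/2)}e_T$ is at most a constant times the left-hand side of \eqref{slack}, plus $O(\ell^{n-2})$. Together with \eqref{local claim} this proves the theorem.
\end{proof}

\section{Rigidity bounds}
\label{rigidity}

In this section $\Lambda$ may be any lattice and $X$ any subset of $\R^n$. If one simply chains neighboring crystals, orientation errors add up over a distance $r$ and are then multiplied by $r$ again. This loses a factor $r^2$. The next theorem loses only about $r$.

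\begin{theorem}
\label{poincare}
There are constants $r_1$ and $C$ such that for all $x$ and all $r\geq r_1$,
\[
E_r(x)\leq r(\log r)^C\av_{B(x,Cr)}E_{r_1}.
\]
\end{theorem}

We begin with the linear model. Let $\|\cdot\|$ be the distance to $0$ in $\R/\Z$ or in $(\R/\Z)^n$. Put $I_M=\{-M,\dots,M\}^n$ and $\Delta_bu(a)=u(a+b)-u(a)$.

\begin{lemma}
\label{korn}
There is a constant $C_0$ with the following property. Let $u=(u_1,\dots,u_n):\Z^n\to(\R/\Z)^n$, and suppose that
\[
\av_{I_{C_0M}}\|\Delta_b\langle b,u\rangle\|\leq\delta\qquad\text{for all }b\in\{0,\pm1\}^n .
\]
Then there are $p\in(\R/\Z)^n$ and a real matrix $A$ with
\[
\av_{a\in I_M}\|u(a)-p-Aa\|\leq CM\delta .
\]
\end{lemma}

\begin{proof}
By a \emph{term} we mean $\pm$ a translate, by a vector of length $O(M)$, of one of the functions $\Delta_b\langle b,u\rangle$.

Fix an integer $1\leq t\leq6M$, put $D_i=\Delta_{te_i}$, and write $\equiv$ for equality up to a sum of $O(t)$ terms. Telescoping gives $\Delta_{tb}\langle b,u\rangle\equiv0$. The choices $b=e_i$ and $b=e_i-e_j$ yield
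\[
D_iu_i\equiv0,\qquad D_iu_j+D_ju_i\equiv0 .
\]
Hence $D_iD_ju_k\equiv0$ whenever two of the indices coincide. For distinct indices, the choice $b=e_i+e_j+e_k$ and the relations above give
\[
0\equiv D_iD_ju_k+D_jD_ku_i+D_kD_iu_j\equiv-D_iD_ju_k .
\]
So $\Delta_{te_i}\Delta_{te_j}u_k\equiv0$ in all cases.

For unequal steps we run the Euclidean algorithm. If $s>t$, then $\Delta_{se_i}\Delta_{te_j}u_k$ is the sum of $\Delta_{(s-t)e_i}\Delta_{te_j}u_k$ and a translate of $\Delta_{te_i}\Delta_{te_j}u_k$. By induction on $s+t$, it is a sum of $O(s+t)$ terms. Therefore $\Delta_a\Delta_{a'}u_k$ is a sum of $O(M)$ terms for all $a,a'\in I_{6M}$.

Put $\eta=M\delta$; we may assume that $\eta$ is small. If $C_0$ is large enough, we obtain $\av_{I_{3M}}\|\Delta_a\Delta_{a'}u\|\leq C\eta$. Averaging over $a'$ shows that for each $a\in I_{2M}$ there is a constant $\gamma(a)$ with
\[
\av_{I_{3M}}\|\Delta_au-\gamma(a)\|\leq C\eta,
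\]
and we take $\gamma(0)=0$. Since $\Delta_{a+a'}u(x)=\Delta_au(x+a')+\Delta_{a'}u(x)$, it follows that
\begin{equation}
\label{almost additive}
\|\gamma(a+a')-\gamma(a)-\gamma(a')\|\leq C\eta\qquad\text{if }a,a',a+a'\in I_{2M}.
\end{equation}

Take one component of $\gamma(te_i)$ for $0\leq t\leq2M$. Lift it to a real function $\beta$ with $\beta(0)=0$ and $|\beta(t+1)-\beta(t)-\beta(1)|\leq C\eta$. The number $\beta(s+t)-\beta(s)-\beta(t)$ is within $C\eta$ of an integer. It vanishes for $t=0$ and changes by $O(\eta)$ when $t$ increases by $1$. So it is $O(\eta)$.

Subtract a linear function so that $\beta(2M)=0$, and let $m=\max|\beta|$. Since $\beta(2M-t)=-\beta(t)+O(\eta)$, some $t\leq M$ has $|\beta(t)|\geq m-C\eta$. Then $m\geq|\beta(2t)|\geq2m-C\eta$, so $m\leq C\eta$.

By \eqref{almost additive} there is thus a real matrix $A$ with $\|\gamma(a)-Aa\|\leq C\eta$ on $I_{2M}$. So the average of $\|u(x')-u(x)-A(x'-x)\|$ over $x,x'\in I_M$ is $O(\eta)$. Fixing a suitable $x$ finishes the proof.
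\end{proof}

A rotation by a small angle $\alpha$ changes the component of a vector in its own direction only by $O(\alpha^2)$. For this reason the linear model is accurate from scale $\rho$ up to scale $\rho^2$.

\begin{proposition}
\label{step}
For all sufficiently large $\rho$ and all $x$,
\[
E_{\rho^2}(x)\leq C\rho\av_{B(x,C\rho^2)}E_{4\rho}.
\]
\end{proposition}

\begin{proof}
Take $x=0$. Let $\bar E$ be the average of $E_{4\rho}$ over $B(0,C_1\rho^2)$, where the constant $C_1$ is large enough for all the balls used below. Put $\sigma=\rho\bar E$. We may assume that $\sigma$ is small.

For each $y$ choose, measurably, a crystal $Z_y$ attaining $E_\rho(y)$, and put $\kappa(y)=\av_{B(y,\rho)}E_{4\rho}$. If $y',y''\in B(y,\rho)$, then $B(y'',4\rho)$ contains both $B(y,\rho)$ and $B(y',\rho)$. Compare $Z_y$ and $Z_{y'}$ with a crystal attaining $E_{4\rho}(y'')$, and average over $y''$. With Lemma~\ref{two crystals} this gives
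\begin{equation}
\label{neighbors}
E_\rho(y)+D_{y,\rho}(Z_y,Z_{y'})\leq C\kappa(y)\qquad\text{if }|y-y'|\leq\rho .
\end{equation}

\emph{Step 1: a reference frame.} By \eqref{neighbors} and Lemma~\ref{two crystals}, the pseudometric $\min\{1,\rho\angle(Z_y,Z_{y'})\}$ is at most $C\kappa(y)$ when $|y-y'|\leq\rho$.

Let $B$ be the ball of radius $C_1\rho^2/2$ around $0$. For $y,y'\in B$ divide the segment between them into a fixed number $O(\rho)$ of equal pieces of length at most $\rho$, and use the triangle inequality. For each $t\in[0,1]$, the average of $\kappa((1-t)y+ty')$ over $y,y'\in B$ is at most $2^n\av_B\kappa\leq C\bar E$. So there is a point $y_0$ for which
\[
\alpha(y)=\min\{1,\rho\angle(Z_y,Z_{y_0})\}
\]
satisfies
\begin{equation}
\label{alpha}
\av_B\alpha\leq C\sigma,\qquad|\alpha(y)-\alpha(y')|\leq C\kappa(y)\quad\text{if }|y-y'|\leq\rho .
\end{equation}
We rotate coordinates so that the identity is a frame of $Z_{y_0}$.

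\emph{Step 2: the displacement.} Fix a basis $\xi_1,\dots,\xi_n$ of the dual lattice $\Lambda^*$. It identifies $\T$ with $(\R/\Z)^n$ by $u_i=\langle\xi_i,u\rangle$. Put $h=\rho/\sum|\xi_i|$ and $y_a=h\sum a_i\xi_i$ for $a\in\Z^n$. Choose an integer $M\asymp\rho$ such that the balls $B(y_a,\rho)$ with $a\in I_M$ cover $B(0,\rho^2)$.

These balls have bounded overlap. So by \eqref{alpha}, the averages over $a\in I_{(C_0+1)M}$ satisfy
\begin{equation}
\label{grid}
\av\kappa(y_a)\leq C\bar E,\qquad\av\alpha(y_a)\leq C\sigma .
\end{equation}

For a threshold $\tau\in[1/2,1)$ call $a$ \emph{regular} if $\alpha(y_a)<\tau$. Let $b\in\{0,\pm1\}^n$. For a uniformly random $\tau$, the probability that exactly one of $a$ and $a+b$ is regular is at most $C\kappa(y_a)$, by \eqref{alpha}. So we can fix $\tau$ such that the proportion of these mixed pairs is at most $C\bar E$.

For regular $a$, the crystal $Z_{y_a}$ has a phase map $\Phi_a$ whose frame satisfies $\|Q_a-I\|=\alpha(y_a)/\rho$. Since $G$ is finite and $\rho$ is large, no other frame is near $I$. Define $u:\Z^n\to\T$ by
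\[
u(a)=\Phi_a(y_a)-y_a\quad\text{if $a$ is regular},\qquad u(a)=0\quad\text{otherwise}.
\]

Suppose that $a$ and $a+b$ are both regular, and put $\xi=\sum b_i\xi_i$. By \eqref{neighbors} and Lemma~\ref{two crystals}, $\Phi_a$ and $\Phi_{a+b}$ differ by $O(\kappa(y_a))$ at $y_{a+b}$. Hence
\[
u(a+b)-u(a)=h(Q_a^{-1}-I)\xi+O(\kappa(y_a)).
\]
The first term has size $O(\alpha(y_a))$. Its inner product with $\xi$ is much smaller:
\[
h\langle\xi,(Q_a^{-1}-I)\xi\rangle=-\tfrac h2|(Q_a-I)\xi|^2=O(\alpha(y_a)/\rho).
\]
Pairs of irregular points contribute nothing, and the mixed pairs have been counted. Since $\sigma/\rho=\bar E$, we obtain from \eqref{grid}
\begin{equation}
\label{differences}
\av_{I_{C_0M}}\|\Delta_b\langle b,u\rangle\|\leq C\bar E,\qquad\av_{I_{C_0M}}\|\Delta_bu\|\leq C\sigma .
\end{equation}

\emph{Step 3: the large crystal.} Lemma~\ref{korn} gives $p$ and $A$ with
\[
\av_{I_M}\|u(a)-p-Aa\|\leq C\sigma .
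\]
By the second estimate in \eqref{differences}, the entries of $A$ are within $C\sigma$ of integers. Subtracting these integers, we may assume that the entries are $O(\sigma)$.

By telescoping the first estimate in \eqref{differences}, we get $\|t\langle b,Ab\rangle\|\leq C\sigma$ for all integers $1\leq t\leq M$. As $\sigma$ is small, this forces $|\langle b,Ab\rangle|\leq C\sigma/M$.

Define a linear map $K$ by $\langle\xi_i,K\xi_j\rangle=A_{ij}/h$. Then $Aa$ corresponds to $Ky_a$, and
\[
\|K\|\leq C\sigma/\rho,\qquad\|K+K^{\mathsf T}\|\leq C\sigma/\rho^2 .
\]
So $I+K$ is within $C\sigma/\rho^2$ of the orthogonal matrix $Q^{-1}=\exp((K-K^{\mathsf T})/2)$.

Let $Y$ be the crystal with phase map $\Phi(y)=p+Q^{-1}y$. For regular $a\in I_M$ we have $|y_a|\leq C\rho^2$, so
\[
|\Phi(y_a)-\Phi_a(y_a)|+\rho\|Q-Q_a\|\leq C\bigl(\|u(a)-p-Aa\|+\sigma+\alpha(y_a)\bigr).
\]
Lemma~\ref{two crystals} and \eqref{neighbors} give
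\[
D_{y_a,\rho}(X,Y)\leq C\bigl(\|u(a)-p-Aa\|+\sigma+\alpha(y_a)+\kappa(y_a)\bigr).
\]
This also holds for irregular $a$, because then $\alpha(y_a)\geq1/2$. Averaging over $I_M$ yields $D_{0,\rho^2}(X,Y)\leq C\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{poincare}]
Choose $r_1\geq64$ so that Proposition~\ref{step} holds for $\rho\geq\sqrt{r_1}$. For $r\geq r_1$ and $r'=4\sqrt r$ it says that
\[
\frac{E_r(x)}r\leq C\av_{B(x,Cr)}\frac{E_{r'}}{r'} .
\]
Since $r'/16=\sqrt{r/16}$, after at most $\log_2\log r+O(1)$ steps we reach a radius $r''$ between $4\sqrt{r_1}$ and $r_1$. There $E_{r''}\leq CE_{r_1}$.

The radii at least halve in each step. So the iterated average is taken against a probability measure supported in $B(x,2Cr)$, whose density is at most that of the first average. The accumulated constant is at most a power of $\log r$.
\end{proof}

\section{Proof of the main theorems}
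\label{proofs}

From now on $n\in\{2,8,24\}$, and $r_1$ is the constant of Theorem~\ref{poincare}.

\begin{proof}[Proof of Theorem~\ref{stability}]
As $\ell\to\infty$, the quantity $\mathcal D_\ell(X)$ tends to $\eps\int\chi^2$. So by Theorem~\ref{local}, the average of $E_{r_1}$ over a period is at most $C\eps$. Now average the inequality of Theorem~\ref{poincare} over a period.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The upper bound is Proposition~\ref{construction}. For the lower bound let $X\subseteq S$ be a code with deficit $\eps$, where $R$ is large, and put $\bar\eps=\max\{\eps,1/R\}$.

For $z\in S$ let $X_z\subseteq T_zS$ be the image under $\log_z$ of the points of $X$ within distance $R$ of $z$. Since $\exp_z$ does not increase distances, $X_z$ is a packing. Let $\mathcal E_r(z)$ be the value of $E_r$ for $X_z$ at the origin.

We first compare neighboring charts. Let $\dist(z,z')\leq s$ and $1\leq r\leq s\leq R/100$. Let $P:T_zS\to T_{z'}S$ be parallel transport along the shortest geodesic, and let $\tau_{z,z'}(y)=P(y-\log_zz')$. On $B(0,5s)$ the differential of $\log_{z'}\circ\exp_z$ is within $Cs^2/R^2$ of $P$. Hence
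\begin{equation}
\label{charts}
|\delta_{\tau_{z,z'}X_z}-\delta_{X_{z'}}|\leq Crs^2/R^2\qquad\text{on }B(0,r).
\end{equation}
If $z$ is uniform in $S$ and $y$ is uniform in $B(0,s)\subseteq T_zS$, then $\exp_zy$ is uniform in $S$. So \eqref{charts} gives
\begin{equation}
\label{transfer}
\av_{z\in S}\;\av_{B(0,s)}E_{r_1}^{X_z}=\av_S\mathcal E_{r_1}+O(s^2/R^2),
\end{equation}
where the superscript indicates the packing.

\emph{Order at bounded scale.} Take $\ell=\sqrt R$. The volume element of $S$ in normal coordinates is $1+O(\ell^2/R^2)$ on the support of $\chi_\ell$. Hence
\[
\av_{z\in S}\mathcal D_\ell(X_z)=\eps\int\chi^2+O(1/R).
\]
Theorem~\ref{local} and \eqref{transfer} give $\av_S\mathcal E_{r_1}\leq C\bar\eps$.

\emph{Order at large scale.} Apply Theorem~\ref{poincare} to each $X_z$, and use \eqref{transfer} again. For $r_1\leq m\leq R^{2/3}$ we obtain
\begin{equation}
\label{grains}
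\av_S\mathcal E_m\leq\Gamma m\,(\bar\eps+m^2/R^2),\qquad\text{where }\Gamma=(\log R)^C .
\end{equation}

\emph{Holonomy.} Put $L=R^{2/3}$ and $m=L/\Gamma^2$. Suppose, for a contradiction, that
\[
\eps\leq m^2/R^2=R^{-2/3}\Gamma^{-4}.
\]
Then \eqref{grains} gives $\av_S\mathcal E_m\leq2\Gamma m^3/R^2$.

Take an equilateral geodesic triangle of side $L$ in a great $2$-sphere of $S$. Mark points $z_0,z_1,\dots,z_k=z_0$ around its boundary, including the vertices, with consecutive distances at most $m/2$ and with $k\leq C\Gamma^2$. After a suitable rotation of the triangle, chosen by averaging over all rotations,
\[
\sum_{j<k}\mathcal E_m(z_j)\leq C\Gamma^3m^3/R^2 .
\]

Let $Z_j\subseteq T_{z_j}S$ be a crystal attaining $\mathcal E_m(z_j)$, with $Z_k=Z_0$, and write $\tau_j=\tau_{z_j,z_{j+1}}$. By \eqref{charts},
\[
D_{0,m/2}(\tau_jZ_j,Z_{j+1})\leq C\bigl(\mathcal E_m(z_j)+\mathcal E_m(z_{j+1})+m^3/R^2\bigr).
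\]
The sum of the right-hand sides is at most $C\Gamma^3m^3/R^2=C\Gamma^{-3}$, so each of them is small. Lemma~\ref{two crystals} therefore gives
\[
\sum_{j<k}\angle(\tau_jZ_j,Z_{j+1})\leq C\,\Gamma^3\frac{m^2}{R^2}=\frac C\Gamma\,\frac{L^2}{R^2}.
\]
Let $H$ be the parallel transport around the triangle. By the triangle inequality, $\angle(HZ_0,Z_0)\leq CL^2/(\Gamma R^2)$.

On the other hand, $H$ is a rotation whose angle is the area of the triangle divided by $R^2$. So $\|H-I\|\asymp L^2/R^2$, which tends to zero. Since $G$ is finite, it follows for large $R$ that
\[
\angle(HZ_0,Z_0)=\|H-I\|\geq cL^2/R^2 .
\]
This is a contradiction, because $\Gamma\to\infty$. Hence $\eps>R^{-2/3}\Gamma^{-4}$, and substituting $R=\lambda/\theta$ proves the theorem.
\end{proof}

The proof also describes the optimal codes. They have $\bar\eps\leq CR^{-2/3}$, so \eqref{grains} applies with $m=R^{2/3}/\Gamma^2$ and gives $\av_S\mathcal E_m\to0$. Thus almost every cap of this radius looks like a piece of a single crystal. Up to a logarithmic factor, this radius is the size of the cells in Proposition~\ref{construction}.

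\end{document}
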